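\documentclass[12pt]{article}
\usepackage{latexsym,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\vol}{{\rm vol}}
\newcommand{\pf}{\noindent{\bf Proof.}\ \ }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}\ \ }

\begin{document}

\title{\bf Optimal Stability in the Gaussian Random Vector Maximum Problem and the Cross-Polytope Mean Width Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X$ be a centered Gaussian vector with $n$ coordinates of unit variance. Sun, Hu and Lan proved for $n=4$, and Mulgund for all $n$, that $E[\max_iX_i]$ is largest when all correlations equal $-\frac1{n-1}$. We strengthen this result in two ways. First, we show that the deficit is at least $c/\sqrt{\log n}$ times the mean square deviation of the correlations from $-\frac1{n-1}$, and that this dependence on $n$ is optimal. Second, we solve the problem for $n=2d$ when the covariance matrix has rank at most $d$: the maximum is then stochastically dominated by the largest absolute value of $d$ independent standard normal variables. It follows that, in every dimension $d$, the regular cross-polytope has the largest mean width among polytopes with $2d$ vertices in the unit ball, the biorthogonal code is optimal for the Gaussian channel, and the cube solves the isoperimetric problem for polytopes with $2d$ facets.
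\end{abstract}

\section{Introduction and main results}

Many questions about Gaussian vectors ask which covariance matrix makes the largest coordinate as large as possible. For $\max_i|X_i|$, with the variances fixed, the answer is independence, by \v{S}id\'ak's inequality \cite{Si}. For $\max_iX_i$ it took much longer to find a proof. The Gaussian random vector maximum (GRVM) conjecture predicted that, for a centered Gaussian vector $(X_1,\dots,X_n)$ with unit variances, $E[\max_iX_i]$ is largest precisely when every correlation equals $-\frac1{n-1}$. Sun, Hu and Lan \cite{SHL} proved this for $n=4$. In 2026 Mulgund \cite{M1} proved it for all $n$, and Su, Yang, Xu and I \cite{SYXI} gave independent proofs of the equality cases. Mulgund \cite{M2} then showed that the same covariance matrix gives the stochastically largest maximum. Jin, Li, Tan and Wang \cite{JLTW} derived this in turn from their solution of the spherical cap conjecture.

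The problem has a geometric form. If $K\subset\R^d$ is compact and convex and $G$ is a standard Gaussian vector in $\R^d$, then the support function and the mean width of $K$ satisfy
\begin{equation}\label{width}
h_K(x)=\max_{y\in K}\langle x,y\rangle,\qquad w(K)=\frac{2E[h_K(G)]}{E\|G\|}.
\end{equation}
Thus the results above say that the regular simplex has the largest mean width among polytopes with $d+1$ vertices in the unit ball $B^d$. See Litvak \cite{Lit} and Kabluchko, Litvak and Zaporozhets \cite{KLZ} for this equivalence and its history.

These results leave two questions. The first is how close to the regular simplex an almost extremal configuration must be. We know of no quantitative answer; the stability theorem of Paatur \cite{Pa} concerns the opposite problem of minimizing the expected maximum over isotropic configurations. The second is what happens when the rank of the covariance matrix is at most $d<n-1$, so that the regular simplex is not available. This question is posed in \cite[Problem 7.2]{M2}; see also \cite[Section 4.2]{JLTW}. Its most prominent case is $n=2d$, where the natural candidate is the regular cross-polytope. For $d\le3$ the optimality of this candidate follows from Fejes T\'oth's work on spherical caps \cite{FT,LS}. Among centrally symmetric configurations it follows from \v{S}id\'ak's inequality, as Balitskiy, Karasev and Tsigler \cite{BKT} observed. Without symmetry, Zlatanov \cite{Zl} showed that the corresponding code is asymptotically optimal at high signal-to-noise ratio. On the dual side, Ivanov \cite{Iv} proved that a polyhedron with $2d$ facets containing $B^d$ has a point of norm at least $\sqrt d$, and Ball, B\"or\"oczky and Naor \cite{BBN} found, up to absolute constants, the least isoperimetric quotient of a polytope with a given number of facets.

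We answer the first question, and we answer the second for $n=2d$ in all dimensions. Let ${\cal G}_n$ be the class of centered Gaussian vectors $X=(X_1,\dots,X_n)$ with unit variances, and let $\Lambda^X$ be the covariance matrix of $X$. Let ${\cal G}_{n,d}$ consist of those $X\in{\cal G}_n$ for which $\Lambda^X$ has rank at most $d$. Throughout, $Z_1,Z_2,\dots$ are independent standard normal variables with density $\varphi$ and distribution function $\Phi$, and
$$
{\cal M}(X)=E\Big[\max_{i\le n}X_i\Big],\qquad a_n=E\Big[\max_{i\le n}Z_i\Big].
$$
If all correlations equal $-\frac1{n-1}$, then $X$ has the law of $\sqrt{\frac n{n-1}}\,\big(Z_i-\frac1n\sum_jZ_j\big)_{i\le n}$, and so ${\cal M}(X)=\sqrt{\frac n{n-1}}\,a_n$.

\begin{thm}\label{stab}
There is an absolute constant $c>0$ such that, for all $n\ge3$ and $X\in{\cal G}_n$,
\begin{equation}\label{stabineq}
{\cal M}(X)\le\sqrt{\frac n{n-1}}\;a_n-\frac{c}{n^2\sqrt{\log n}}\sum_{k\ne l}\Big(\Lambda^X_{kl}+\frac1{n-1}\Big)^2 .
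\end{equation}
The dependence on $n$ is optimal: there is an absolute constant $C$ such that, for every $n\ge3$, inequality (\ref{stabineq}) with $C$ in place of $c$ fails for some $X\in{\cal G}_n$.
\end{thm}

The main theorem of \cite{SHL} is what remains of (\ref{stabineq}) for $n=4$ if one only records when the last sum vanishes. To state the second result, put
$$
\kappa(r)=\frac{\varphi(r)}{2\Phi(r)-1},\qquad \Theta(t)=\int_t^\infty\kappa(r)\big[1-2r\kappa(r)\big]\,dr,\qquad r,t>0.
$$

\begin{thm}\label{cross}
Let $n,d\ge1$, $X\in{\cal G}_{n,d}$ and $t>0$. Then
\begin{equation}\label{general}
P\Big\{\max_{i\le n}X_i\le t\Big\}\ge\big[2\Phi(t)-1\big]^d\,e^{(2d-n)\Theta(t)}.
\end{equation}
In particular, if $n=2d$, then
\begin{equation}\label{sharp}
P\Big\{\max_{i\le 2d}X_i\le t\Big\}\ge P\Big\{\max_{j\le d}|Z_j|\le t\Big\}
\quad\mbox{and}\quad {\cal M}(X)\le E\Big[\max_{j\le d}|Z_j|\Big].
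\end{equation}
In either inequality of (\ref{sharp}), equality holds if and only if some permutation of the coordinates of $X$ has the law of $(Z_1,-Z_1,\dots,Z_d,-Z_d)$.
\end{thm}

Theorem \ref{cross} has the following geometric consequences. No symmetry is assumed in any of them, and to our knowledge they are new for $d\ge4$.

\begin{thm}\label{geom}
Let $d\ge2$.

(i) Among polytopes in $B^d$ with at most $2d$ vertices, the mean width is maximized exactly by the regular cross-polytopes inscribed in $B^d$.

(ii) A convex polytope with at most $2d$ facets that contains $B^d$ has volume at least $2^d$. Equality holds only for the cubes circumscribed about $B^d$.

(iii) A $d$-dimensional convex polytope $K\subset\R^d$ with at most $2d$ facets has surface area at least $2d\,\vol(K)^{(d-1)/d}$. Equality holds only for cubes.
\end{thm}

For Theorem \ref{stab} we add a common normal variable to all coordinates and compare the result with an independent vector. This reduction, and the comparison without a remainder term, are due to Mulgund \cite{M1}. He obtains the comparison by tilting a product inequality for centered log-concave functions (cf.\ Nakamura and Tsuji \cite{NT}). We construct instead a martingale that never leaves the polyhedron in question, and its cost contains an explicit remainder. The starting point of the martingale plays the role of Mulgund's tilt. The conversion of a martingale into a drift is borrowed from Eldan, Mikulincer and Zhai \cite{EMZ}; see also Lehec \cite{Le}.

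For Theorem \ref{cross} we study an extremal configuration through its first order conditions, as is done for the simplex in \cite{SHL} and \cite{JLTW}. These conditions say that every facet of a certain polyhedron touches the inscribed ball at its Gaussian barycenter, the analogue of Lindel\"of's classical condition. They give two moment identities. The decisive ingredient is a sharp one-dimensional inequality which matches these identities, and which we deduce from the convexity of a function $h$ built from a monotone transport map.

Section 2 contains the martingale construction, and Section 3 the proof of Theorem \ref{stab}. Section 4 treats the first order conditions, which are used in Section 5 to prove Theorems \ref{cross} and \ref{geom}. The one-dimensional inequality is proved in Section 6. Section 7 discusses codes and the cases that remain open, and the Appendix collects facts on the truncated normal law. From now on $c$ and $C$ denote positive absolute constants that may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$. For a matrix, $\|\cdot\|$ is the Hilbert--Schmidt norm and $\preceq$ is the semidefinite order.

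\section{A lower bound for the distribution function}

For $\tau\in\R$ let $\lambda(\tau)=\varphi(\tau)/\Phi(\tau)$ and $\delta(\tau)=\tau+\lambda(\tau)$. By Lemma \ref{app} of the Appendix, $\delta$ is a diffeomorphism from $\R$ onto $(0,\infty)$. We may therefore define smooth functions $\Psi$ and $\nu$ on $(0,\infty)$ by
\begin{equation}\label{defPsi}
\Psi(\delta(\tau))=-\log\Phi(\tau)-\tfrac12\lambda(\tau)^2,\qquad \nu(\delta(\tau))=\lambda(\tau)\delta(\tau).
\end{equation}
The same lemma gives
\begin{equation}\label{Psi}
0<\nu<1,\quad \Psi>0,\quad \Psi(0+)=\infty,\quad y\Psi'(y)=-\nu(y),\quad \Psi''=\frac{\nu}{1-\nu}.
\end{equation}

\begin{lem}\label{matrix}
Let $u_1,\dots,u_n\in\R^p$ be unit vectors with Gram matrix $R$, and let $\nu_1,\dots,\nu_n\in(0,1)$. Define
$$
H=\sum_{i=1}^n\frac{\nu_i}{1-\nu_i}\,u_iu_i^T,\qquad A=(I+H)^{-1},\qquad
\Gamma=\sum_{i=1}^n\nu_i-\tr(AHA)-\|I-A\|^2 .
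$$
Then
\begin{equation}\label{gap}
\Gamma\ge\frac1{1+\sum_k\nu_k}\sum_{i\ne j}(1-\nu_i)\,\nu_i\nu_j\,R_{ij}^2\ \ge0 .
\end{equation}
\end{lem}

\pf Since $I-A=HA$, we have $\tr(AHA)+\|I-A\|^2=\tr(H(I+H)^{-1})$. Let $D$ be the diagonal matrix with entries $\nu_i/(1-\nu_i)$. The $n\times n$ matrix $N=D^{1/2}RD^{1/2}$ has the same nonzero eigenvalues as $H$. Hence $\tr(H(I+H)^{-1})=n-\tr(I+N)^{-1}$, and
$$
\Gamma=\tr(I+N)^{-1}-\sum_i(1-\nu_i).
$$
Write $I+N=(I+D)^{1/2}(I+J)(I+D)^{1/2}$, where $J_{ii}=0$ and $J_{ij}=\sqrt{\nu_i\nu_j}\,R_{ij}$ for $i\ne j$. Then $I+J$ is positive definite, and
$$
\Gamma=\sum_i(1-\nu_i)\big([(I+J)^{-1}]_{ii}-1\big).
$$
The matrix $J+{\rm diag}(\nu_i)$ is positive semidefinite with trace $\sum_k\nu_k$, so $I+J\preceq(1+\sum_k\nu_k)I$. Consequently
$$
(I+J)^{-1}=I-J+J(I+J)^{-1}J\succeq I-J+\frac{J^2}{1+\sum_k\nu_k}.
$$
Comparing diagonal entries gives (\ref{gap}).\eop

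In the rest of this section, $u_1,\dots,u_n\in\R^p$ are unit vectors for which there exists $e\in\R^p$ with
\begin{equation}\label{e}
\langle u_i,e\rangle=1\quad(1\le i\le n),\qquad \|e\|^2=n .
\end{equation}
Fix $t\in\R$ and let $K_t=\{x\in\R^p:\langle u_i,x\rangle\le t\mbox{ for all }i\}$. For $0\le r<1$ and $x\in{\rm int}\,K_t$, define
$$
y_i(r,x)=\frac{t-\langle u_i,x\rangle}{\sqrt{1-r}},\qquad L(r,x)=\sum_{i=1}^n\Psi(y_i(r,x)).
$$
Let $H,A,\Gamma$ be the functions of $(r,x)$ obtained from Lemma \ref{matrix} with $\nu_i=\nu(y_i(r,x))$. The matrix $A$ is smooth in $(r,x)$ and satisfies $0\preceq A\preceq I$. The point $x_0=-\lambda(t)e$ lies in ${\rm int}\,K_t$, because $t-\langle u_i,x_0\rangle=\delta(t)>0$. By (\ref{defPsi}) and (\ref{e}),
\begin{equation}\label{L0}
L_0:=L(0,x_0)=-n\log\Phi(t)-\tfrac12\|x_0\|^2 .
\end{equation}
Let $B$ be a standard Brownian motion in $\R^p$, and let $\gamma_p$ be the standard Gaussian measure.

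\begin{pro}\label{mart}
The equation $d\xi_r=A(r,\xi_r)\,dB_r$, $\xi_0=x_0$, has a strong solution on $[0,1)$ with values in ${\rm int}\,K_t$. It satisfies $E[L(r,\xi_r)]\le L_0$ for $r<1$, and
\begin{equation}\label{lower}
\log\gamma_p(K_t)\ge n\log\Phi(t)+E\int_0^1\frac{\Gamma(r,\xi_r)}{2(1-r)}\,dr .
\end{equation}
\end{pro}

\pf By (\ref{Psi}) and the definition of $\Gamma$,
$$
\partial_rL=-\frac{\sum_i\nu_i}{2(1-r)},\qquad \nabla_x^2L=\frac H{1-r},\qquad
\partial_rL+\frac12\tr(A\,\nabla_x^2L\,A)=-\frac{\Gamma+\|I-A\|^2}{2(1-r)} .
$$
The equation has a unique strong solution until it leaves every compact subset of $[0,1)\times{\rm int}\,K_t$. For large integers $k$, let $\zeta_k$ be the first time at which $r\ge1-1/k$, $L(r,\xi_r)\ge k$ or $\|\xi_r\|\ge k$. Since $\Psi>0$ and $\Psi(0+)=\infty$, the process $(r,\xi_r)$ stays in such a compact set up to time $\zeta_k$. It\^o's formula gives, for $r\le1$,
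\begin{equation}\label{ito}
E\big[L(r\wedge\zeta_k,\xi_{r\wedge\zeta_k})\big]+E\int_0^{r\wedge\zeta_k}\frac{\Gamma+\|I-A\|^2}{2(1-z)}\,dz=L_0 ,
\end{equation}
where $\Gamma$ and $A$ are evaluated at $(z,\xi_z)$. Both terms on the left are nonnegative, and $E\|\xi_{\zeta_k}\|^2\le\|x_0\|^2+p$. Therefore
$$
P\{\zeta_k<1-1/k\}\le\frac{L_0}k+\frac{\|x_0\|^2+p}{k^2}\longrightarrow0 ,
$$
so $\zeta_k\uparrow1$ almost surely and the solution exists on $[0,1)$. Letting $k\to\infty$ in (\ref{ito}), we obtain $E[L(r,\xi_r)]\le L_0$ and
\begin{equation}\label{cost}
E\int_0^1\frac{\Gamma+\|I-A\|^2}{2(1-z)}\,dz\le L_0 .
\end{equation}
The martingale $\xi$ is bounded in $L^2$, so it converges to some $\xi_1\in K_t$.

Define
$$
v_r=x_0+\int_0^r\frac{A-I}{1-z}\,dB_z,\qquad r<1 .
$$
It\^o's product rule shows that $\xi_r=B_r+\int_0^rv_z\,dz+(1-r)v_r$. By the It\^o isometry, Fubini's theorem and (\ref{cost}),
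\begin{equation}\label{energy}
E\int_0^1\|v_r\|^2dr=\|x_0\|^2+E\int_0^1\frac{\|I-A\|^2}{1-z}\,dz<\infty ,
\end{equation}
and $(1-r)^2E\|v_r\|^2\le(1-r)^2\|x_0\|^2+2(1-r)L_0\to0$ as $r\uparrow1$. Hence $B_1+\int_0^1v_r\,dr=\xi_1\in K_t$ almost surely.

We now use one half of the Bou\'e--Dupuis formula \cite{BD}: if $F$ is a bounded Borel function on $\R^p$ and $v$ is progressively measurable with $E\int_0^1\|v_r\|^2dr<\infty$, then
$$
-\log E\big[e^{-F(B_1)}\big]\le E\Big[F\Big(B_1+\int_0^1v_r\,dr\Big)+\frac12\int_0^1\|v_r\|^2dr\Big].
$$
Take $F=k1_{\R^p\setminus K_t}$ and let $k\to\infty$. Together with (\ref{energy}) and (\ref{cost}), this yields
$$
-\log\gamma_p(K_t)\le\frac12E\int_0^1\|v_r\|^2dr\le\frac12\|x_0\|^2+L_0-E\int_0^1\frac{\Gamma}{2(1-z)}\,dz .
$$
By (\ref{L0}), this is (\ref{lower}).\eop

\section{Proof of Theorem \ref{stab}}

\noindent{\it Step 1.}\ \ Choose unit vectors $w_1,\dots,w_n\in\R^n$ with Gram matrix $\Lambda^X$. In $\R^p$, $p=n+1$, put
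$$
u_i=\Big(\sqrt{1-\tfrac1n}\;w_i,\ \tfrac1{\sqrt n}\Big),\qquad e=(0,\sqrt n).
$$
Then (\ref{e}) holds, and the Gram matrix $R$ of the unit vectors $u_i$ satisfies
\begin{equation}\label{Rij}
R_{ij}=\Big(1-\frac1n\Big)\Big(\Lambda^X_{ij}+\frac1{n-1}\Big),\qquad i\ne j .
\end{equation}
Let $G$ be a standard Gaussian vector in $\R^p$. Its last coordinate adds the same centered variable to every $\langle u_i,G\rangle$. Hence $E[\max_i\langle u_i,G\rangle]=\sqrt{1-1/n}\,{\cal M}(X)$, and
\begin{equation}\label{deficit}
a_n-\sqrt{1-\tfrac1n}\;{\cal M}(X)=\int_{-\infty}^\infty\big[\gamma_p(K_t)-\Phi(t)^n\big]\,dt .
\end{equation}
By (\ref{gap}) and (\ref{lower}), the integrand is nonnegative.

\step2 Define $t_n\ge4$ by $\varphi(t_n)/t_n=\varphi(4)/(4n)$. Then $t_n\le C\sqrt{\log n}$. Fix $t\in[t_n,t_n+1/t_n]$. We have
\begin{equation}\label{window}
\frac{\varphi(t)}t\asymp\frac1n,\qquad L_0\le-n\log\Phi(t)\le C .
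\end{equation}
Fix also $r\in[0,t^{-2}]$. With $\xi$ as in Proposition \ref{mart}, we abbreviate $y_i=y_i(r,\xi_r)$ and $\nu_i=\nu(y_i)$.

We first bound the denominator in (\ref{gap}), using Lemma \ref{app}(ii). If $y_k\le t$, then $\nu_k\le Ct^2\Psi(y_k)$. If $y_k>t$, then $\nu_k\le Cy_k\varphi(y_k)\le Ct\varphi(t)\le Ct^2/n$. Thus
$$
1+\sum_k\nu_k\le Ct^2\big[1+L(r,\xi_r)\big].
$$
Since $E[L(r,\xi_r)]\le L_0\le C$, Markov's inequality gives an absolute constant $C_1$ such that the event $\Omega_0=\{1+\sum_k\nu_k\le C_1t^2\}$ has probability at least $3/4$.

Next, $\|Au_i\|\le1$ implies $E[\langle u_i,\xi_r-x_0\rangle^2]\le r\le t^{-2}$. So the event $\Omega_i=\{|\langle u_i,\xi_r-x_0\rangle|\le3/t\}$ has probability at least $8/9$. Recall that $t-\langle u_i,x_0\rangle=t+\lambda(t)$, where $0<\lambda(t)<1/t$ because $\lambda(t)\delta(t)<1$. Moreover, $1\le(1-r)^{-1/2}\le1+t^{-2}$. It follows that, on $\Omega_i$,
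$$
2<t-\frac3t\le y_i\le t+\frac6t .
$$
By Lemma \ref{app}(ii) and (\ref{window}), we get $\nu_i\asymp t\varphi(t)\asymp t^2/n$ and $1-\nu_i\ge c$ on $\Omega_i$.

For $i\ne j$, the event $\Omega_0\cap\Omega_i\cap\Omega_j$ has probability greater than $1/2$. Taking expectations term by term in (\ref{gap}), we find
$$
E[\Gamma(r,\xi_r)]\ge\frac{c\,t^2}{n^2}\sum_{i\ne j}R_{ij}^2,\qquad 0\le r\le t^{-2}.
$$
We insert this into (\ref{lower}) and use $e^x-1\ge x$ and $\Phi(t)^n\ge c$. The result is
$$
\gamma_p(K_t)-\Phi(t)^n\ge\frac c{n^2}\sum_{i\ne j}R_{ij}^2,\qquad t_n\le t\le t_n+\frac1{t_n}.
$$
This interval has length at least $c/\sqrt{\log n}$, so (\ref{stabineq}) follows from (\ref{Rij}) and (\ref{deficit}).

\step3 It remains to prove optimality. Let $m=\lceil n/2\rceil\ge2$ and $k=n-m+1$, so that $k\le n\le2k$. Let $X$ consist of $m$ copies of $Z_1$ followed by $Z_2,\dots,Z_k$. Then ${\cal M}(X)=a_k$, and the sum in (\ref{stabineq}) is at least $m(m-1)\ge n^2/8$. If $Y,Y'$ are independent copies of $\max_{i\le k}Z_i$, then
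$$
a_{2k}-a_k=\tfrac12E|Y-Y'|\le\sqrt{{\rm Var}(Y)}\le\frac C{\sqrt{\log k}},
$$
by the classical bound ${\rm Var}(Y)\le C/\log k$ (see, e.g., \cite{Ch}). Since $a_n\le\sqrt{2\log n}$, we conclude that
$$
\sqrt{\frac n{n-1}}\;a_n-{\cal M}(X)\le\frac{a_n}n+a_{2k}-a_k\le\frac C{\sqrt{\log n}} .
$$
Hence (\ref{stabineq}) fails for this $X$ once $c$ exceeds an absolute constant.\eop

\section{First order conditions for $Q(s,u)$}

Fix $n,d\ge1$. For $u=(u_1,\dots,u_n)\in(S^{d-1})^n$ and $s\ge0$, define
$$
K(u)=\{x\in\R^d:\langle u_i,x\rangle\le1\mbox{ for all }i\},\qquad Q(s,u)=\int_{K(u)}e^{-s\|x\|^2/2}dx .
$$
Note that $B^d\subset K(u)$. Every $X\in{\cal G}_{n,d}$ has the law of $(\langle u_i,G\rangle)_{i\le n}$ for some $u$, where $G$ is a standard Gaussian vector in $\R^d$. In that case
\begin{equation}\label{PQ}
P\Big\{\max_iX_i\le t\Big\}=\Big(\frac{t^2}{2\pi}\Big)^{d/2}Q(t^2,u),\qquad t>0 .
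\end{equation}
We will compare $K(u)$ with the cube $[-1,1]^d$. To this end let
$$
q(s)=\int_{-1}^1e^{-sx^2/2}dx,\qquad f_s(x)=\frac{e^{-sx^2/2}}{q(s)}\,1_{[-1,1]}(x),
$$
$$
\beta_s=f_s(1),\qquad \sigma_s^2=\int_{-1}^1x^2f_s(x)\,dx .
$$
Integration by parts and differentiation under the integral sign give
\begin{equation}\label{beta}
2\beta_s=1-s\sigma_s^2,\qquad (\log q)'(s)=-\tfrac12\sigma_s^2 .
\end{equation}
Since $q(t^2)=\sqrt{2\pi}\,[2\Phi(t)-1]/t$, we have $\beta_{t^2}=t\kappa(t)$. Thus (\ref{beta}) and the substitution $s=r^2$ show that
\begin{equation}\label{Theta}
\Theta(t)=\frac12\int_{t^2}^\infty\beta_s\sigma_s^2\,ds .
\end{equation}

Throughout this section, $s\ge0$ is fixed and $u$ is a minimum point of $Q(s,\cdot)$ with $Q(s,u)<\infty$. If $s=0$, finiteness means that $K(u)$ is bounded. Let $\eta$ be a random point of $K=K(u)$ with density $\omega(x)=e^{-s\|x\|^2/2}/Q(s,u)$, and let $\Sigma=E[\eta\eta^T]$. After relabeling, let $u_1,\dots,u_m$, $m\le n$, be the distinct vectors in $u$. For $i\le m$ put
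$$
{\cal F}_i=\{x\in K:\langle u_i,x\rangle=1\},\qquad b_i=\int_{{\cal F}_i}\omega\,d{\cal H}^{d-1},\qquad \eta_i=\langle u_i,\eta\rangle ,
$$
where ${\cal H}^{d-1}$ is Hausdorff measure. The point $u_i$ satisfies all the other constraints strictly. Hence ${\cal F}_i$ is a facet of $K$ and $b_i>0$.

\begin{lem}\label{ident}
We have
\begin{equation}\label{ids}
\sum_{i=1}^mb_iu_i=-sE[\eta],\qquad \sum_{i=1}^mb_iu_iu_i^T=I-s\Sigma .
\end{equation}
\end{lem}

\pf We first show that
\begin{equation}\label{bary}
\int_{{\cal F}_i}x\,\omega(x)\,d{\cal H}^{d-1}(x)=b_iu_i .
\end{equation}
This is trivial for $d=1$. For $d\ge2$, take a unit vector $\theta\perp u_i$ and replace every copy of $u_i$ in $u$ by $(u_i+\varepsilon\theta)/\sqrt{1+\varepsilon^2}$. Call the new configuration $u^\varepsilon$. Let $K'$ be the intersection of the half-spaces $\{\langle u_j,x\rangle\le1\}$ over $j\le m$, $j\ne i$. Writing $x=z+ru_i$ with $z\perp u_i$, we have
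$$
\frac{Q(s,u^\varepsilon)}{Q(s,u)}-1=\int_{u_i^\perp}\int_1^{\sqrt{1+\varepsilon^2}-\varepsilon\langle\theta,z\rangle}(1_{K'}\,\omega)(z+ru_i)\,dr\,dz ,
$$
where the inner integral is oriented. The bounding hyperplanes are distinct, so $z+u_i\notin\partial K'$ for almost every $z$. For $0<|\varepsilon|\le1$, the inner integral divided by $\varepsilon$ is bounded in absolute value by $(1+\|z\|)e^{-s\|z\|^2/2}/Q(s,u)$. When $s=0$, the polytopes $K(u^\varepsilon)$ stay in a fixed bounded set for small $\varepsilon$. In either case dominated convergence applies, and the derivative at $\varepsilon=0$ equals $-\int_{{\cal F}_i}\langle\theta,x\rangle\,\omega\,d{\cal H}^{d-1}$. It vanishes by minimality. Since $\langle u_i,x\rangle=1$ on ${\cal F}_i$, this proves (\ref{bary}).

Now $\nabla\omega=-sx\,\omega$. The Gauss--Green theorem on $K$, applied to $\omega$ and to $x_k\omega$ for $1\le k\le d$, gives
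$$
-sE[\eta]=\sum_{i=1}^mb_iu_i,\qquad I-s\Sigma=\sum_{i=1}^mu_i\Big(\int_{{\cal F}_i}x\,\omega\,d{\cal H}^{d-1}\Big)^T .
$$
If $K$ is unbounded, then $s>0$ and there is no contribution from infinity. The lemma follows from (\ref{bary}).\eop

The next proposition depends on the one-dimensional Theorem \ref{oned}, whose proof in Section 6 is independent of the present section.

\begin{pro}\label{moment}
We have
\begin{equation}\label{mom}
E\|\eta\|^2\ge d\sigma_s^2-(n-2d)\beta_s\sigma_s^2 .
\end{equation}
If $n=2d$ and equality holds, then $\{u_1,\dots,u_{2d}\}=\{\pm w_1,\dots,\pm w_d\}$ for an orthonormal basis $w_1,\dots,w_d$.
\end{pro}

\pf We write $\beta=\beta_s$ and $\sigma=\sigma_s$. The density of $\eta_i$ is $e^{-sr^2/2}g_i(r)$, where
$$
g_i(r)=\frac1{Q(s,u)}\int_{u_i^\perp}1_K(z+ru_i)\,e^{-s\|z\|^2/2}dz .
$$
Marginals of log-concave functions are log-concave \cite{Pr}, so $g_i$ is log-concave. It vanishes for $r>1$, and it is left continuous at $1$ by dominated convergence. The value of the density at $1$ is $b_i$. Theorem \ref{oned} therefore gives
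\begin{equation}\label{each}
b_iE[\eta_i^2]+b_iE[\eta_i]+\beta\sigma^2\ge2\sigma^2b_i,\qquad 1\le i\le m .
\end{equation}
Let $y=\tr\Sigma/d=E\|\eta\|^2/d$. By (\ref{ids}) and the Cauchy--Schwarz inequality $\tr\Sigma^2\ge dy^2$,
\begin{align*}
\sum_ib_i&=\tr(I-s\Sigma)=d(1-sy),\\
\sum_ib_iE[\eta_i]&=-s\|E[\eta]\|^2\le0,\\
\sum_ib_iE[\eta_i^2]&=\tr\big((I-s\Sigma)\Sigma\big)\le dy(1-sy).
\end{align*}
Summing (\ref{each}) and using $m\le n$, we arrive at
$$
d(y-2\sigma^2)(1-sy)+n\beta\sigma^2\ge0 .
$$
By (\ref{beta}), $n\beta\sigma^2=d\sigma^2(1-s\sigma^2)+(n-2d)\beta\sigma^2$. So the last inequality is the same as
\begin{equation}\label{square}
d(y-\sigma^2)-ds(y-\sigma^2)^2+(n-2d)\beta\sigma^2\ge0 ,
\end{equation}
and (\ref{mom}) follows.

Suppose that $n=2d$ and $y=\sigma^2$. Then (\ref{square}) is an equality, and so is every inequality that led to it. Thus $m=2d$ and $s\,\tr\Sigma^2=sdy^2$, which gives $s\Sigma=s\sigma^2I$. Also, by the equality case of Theorem \ref{oned}, every $\eta_i$ has density $f_s$. In particular $b_i=\beta$ and $K\subset\{x:\langle u_i,x\rangle\ge-1\}$. The point $-u_i\in B^d\subset K$ is then a boundary point of $K$. Hence $\langle u_j,-u_i\rangle=1$ for some $j$, that is, $u_j=-u_i$. So the $u_i$ form $d$ antipodal pairs $\pm w_1,\dots,\pm w_d$. By (\ref{ids}) and (\ref{beta}),
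$$
2\beta\sum_{j=1}^dw_jw_j^T=(1-s\sigma^2)I=2\beta I .
$$
The square matrix with columns $w_j$ is therefore orthogonal.\eop

\section{Proofs of Theorems \ref{cross} and \ref{geom}}

\subsection{Proof of Theorem \ref{cross}}

\noindent{\it Step 1.}\ \ For $s>0$ and $u\in(S^{d-1})^n$, define
$$
\Delta(s,u)=\log Q(s,u)-d\log q(s)+(n-2d)\Theta(\sqrt s),\qquad \Delta(s)=\min_u\Delta(s,u).
$$
By dominated convergence, $\Delta(s,u)$ is jointly continuous and is differentiable in $s$. So the minimum is attained and $\Delta(s)$ is continuous. In view of (\ref{PQ}),
\begin{equation}\label{Delta}
\Delta(t^2,u)=\log\frac{P\{\max_iX_i\le t\}}{[2\Phi(t)-1]^d}+(n-2d)\Theta(t).
\end{equation}
Thus (\ref{general}) amounts to $\Delta(s)\ge0$ for all $s>0$. The probability in (\ref{Delta}) lies between $\gamma_d(tB^d)$ and $1$, so $\Delta(s)\to0$ as $s\to\infty$.

Fix $s>0$ and let $u$ minimize $Q(s,\cdot)$. By (\ref{beta}), (\ref{Theta}) and Proposition \ref{moment},
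\begin{equation}\label{deriv}
\partial_s\Delta(s,u)=-\frac12\Big[E\|\eta\|^2-d\sigma_s^2+(n-2d)\beta_s\sigma_s^2\Big]\le0 .
\end{equation}
Since $\Delta(s+\varepsilon)-\Delta(s)\le\Delta(s+\varepsilon,u)-\Delta(s,u)$, it follows that
$$
\limsup_{\varepsilon\downarrow0}\frac{\Delta(s+\varepsilon)-\Delta(s)}\varepsilon\le0 .
$$
A continuous function with this property at every point is nonincreasing. Hence $\Delta(s)\ge\lim_{s'\to\infty}\Delta(s')=0$, which proves (\ref{general}).

\step2 Let $n=2d$. The first inequality in (\ref{sharp}) is (\ref{general}). Suppose that it is an equality for some $t>0$, and put $s=t^2$. Then $\Delta(s,u)=0$, so $u$ minimizes $Q(s,\cdot)$. Furthermore, the nonnegative differentiable function $\Delta(\cdot,u)$ vanishes at $s$, so $\partial_s\Delta(s,u)=0$. By (\ref{deriv}), equality holds in (\ref{mom}). Proposition \ref{moment} now shows that $X$ has the stated law. The converse is clear.

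Finally,
\begin{equation}\label{tail}
{\cal M}(X)\le\int_0^\infty P\Big\{\max_iX_i>t\Big\}dt\le\int_0^\infty P\Big\{\max_{j\le d}|Z_j|>t\Big\}dt=E\Big[\max_{j\le d}|Z_j|\Big].
\end{equation}
If $X$ does not have the stated law, then the inequality between the integrands is strict for every $t>0$.\eop

\subsection{Proof of Theorem \ref{geom}}

In this subsection $n=2d$. Lists of fewer than $2d$ vertices or normals are completed by repetition.

(i) Let $K$ be the convex hull of the points $r_iu_i$, $1\le i\le2d$, with $u_i\in S^{d-1}$ and $0\le r_i\le1$. For $t>0$ we have $\{h_K\le t\}\supset tK(u)$. Hence, by Theorem \ref{cross},
$$
\gamma_d\{h_K\le t\}\ge\gamma_d(tK(u))\ge[2\Phi(t)-1]^d .
$$
As in (\ref{tail}), $E[h_K(G)]\le E[\max_{j\le d}|Z_j|]$, and the right side is the value for the regular cross-polytope. If equality holds, then both displayed inequalities are equalities for almost every $t>0$. The second one forces the $u_i$ to be $\pm w_1,\dots,\pm w_d$ for an orthonormal basis, and the first one then forces $r_i=1$ for all $i$. The assertion follows from (\ref{width}).

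(ii) Let $u$ be the list of outer unit normals of the given polytope $K$. Since $B^d\subset K$, we have $K(u)\subset K$. By Theorem \ref{cross},
\begin{equation}\label{Qq}
Q(s,u)\ge q(s)^d,\qquad s>0 .
\end{equation}
Letting $s\downarrow0$ gives $\vol(K)\ge Q(0,u)\ge2^d$. The bound $Q(0,u')\ge2^d$ holds in the same way for every $u'\in(S^{d-1})^{2d}$.

Suppose that $\vol(K)=2^d$. Then $K=K(u)$, the configuration $u$ minimizes $Q(0,\cdot)$, and (\ref{Qq}) becomes an equality at $s=0$. Comparing the right logarithmic derivatives of its two sides at $s=0$, we get $E\|\eta\|^2\le d\sigma_0^2$ for $\eta$ uniform on $K$. So equality holds in (\ref{mom}) with $s=0$, and $K$ is a cube circumscribed about $B^d$.

(iii) We use the classical argument for Lindel\"of's theorem. Let $S(K)$ be the surface area of $K$, and let $u$ be its list of outer unit normals. Then $K(u)$ is bounded and $h_{K(u)}(u_i)=1$ for all $i$. So the mixed volume $V(K,\dots,K,K(u))$ equals $S(K)/d$. Minkowski's inequality \cite[Theorem 7.2.1]{Sch} states that
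$$
V(K,\dots,K,K(u))\ge\vol(K)^{(d-1)/d}\,\vol(K(u))^{1/d},
$$
with equality exactly when $K$ and $K(u)$ are homothetic. Both the inequality and the equality case in (iii) now follow from (ii).\eop

\section{Convexity of $h$}

We keep the notation $f_s,\beta_s,\sigma_s$ of Section 4 and prove the inequality that was used in (\ref{each}).

\begin{thm}\label{oned}
Let $s\ge0$, and let $f(x)=e^{-sx^2/2}g(x)$ be a probability density on $\R$. Assume that $g$ is log-concave, vanishes on $(1,\infty)$ and is left continuous at $1$, and that $b=f(1)>0$. Then
\begin{equation}\label{key}
\int(x^2+x)f(x)\,dx+\frac{\beta_s\sigma_s^2}{b}\ge2\sigma_s^2 ,
\end{equation}
with equality if and only if $f=f_s$ almost everywhere.
\end{thm}

\pf Let $a=\inf\{x:f(x)>0\}\in[-\infty,1)$. On $(a,1]$, the function $W=-\log g$ is finite, convex and continuous. Define the increasing bijection $T:(-1,1]\to(a,1]$ by
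$$
\int_{T(x)}^1f(z)\,dz=\int_x^1f_s(z)\,dz .
$$
It pushes $f_s$ forward to $f$. It is of class $C^1$, with $T(1)=1$ and $\rho:=T'=f_s/(f\circ T)>0$. Put
$$
U(x)=T(x)-x,\qquad h(x)=U'(x)-sxU(x).
$$
Then $h$ is continuous on $(-1,1]$, and
\begin{equation}\label{hfacts}
h(1)=\frac{\beta_s}b-1,\qquad (f_sU)'=f_sh .
\end{equation}

\step1 We show that $h$ is convex. (For $s=0$ this follows from the known concavity of a log-concave density composed with its quantile function; see Bobkov \cite{Bo}.) We have
$$
\log\rho(x)=-\frac{sx^2}2+\frac{sT(x)^2}2+W(T(x))-\log q(s).
$$
Hence $\rho$ and $h$ are locally Lipschitz on $(-1,1)$. Let $W'$ be the right derivative of $W$, and let $Y=sT+W'\circ T$. Then
\begin{equation}\label{rho}
\rho'=\rho\,(\rho Y-sx)\quad\mbox{almost everywhere}.
\end{equation}
Since $W'\circ T$ is nondecreasing, $dY\ge s\rho\,dx$ as measures on $(-1,1)$.

From $h=\rho-1-sx(T-x)$ and (\ref{rho}), we see that $h'$ agrees almost everywhere with
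$$
k=\rho^2Y-2sx\rho-sT+2sx ,
$$
which is locally of bounded variation. The product rule for a Lipschitz function and a function of bounded variation, together with (\ref{rho}), gives
\begin{align*}
dk&=\rho^2\,dY+\big[2\rho'(\rho Y-sx)-3s\rho+2s\big]dx\\
&\ge\Big[\frac{2(\rho')^2}\rho+s(\rho^3-3\rho+2)\Big]dx
=\Big[\frac{2(\rho')^2}\rho+s(\rho-1)^2(\rho+2)\Big]dx\ \ge0 .
\end{align*}
So $h$ is convex on $(-1,1)$, and by continuity on $(-1,1]$.

\step2 Let $\ell$ be the affine function that agrees with $h$ at $0$ and $1$. By Step 1, $h\ge\ell$ on $(-1,0]$ and $h\le\ell$ on $[0,1]$. Therefore
\begin{equation}\label{chord}
x(x+1)h(x)\le x(x+1)\ell(x),\qquad -1<x\le1 .
\end{equation}
Because $f_s$ is even,
\begin{equation}\label{affine}
\int_{-1}^1x(x+1)\ell(x)f_s(x)\,dx=\sigma_s^2\,\ell(1)=\sigma_s^2\,h(1).
\end{equation}
On the other hand, by (\ref{hfacts}) and $U(1)=0$, for $-1<r<0$ we have
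\begin{equation}\label{parts}
\int_r^1x(x+1)hf_s\,dx=-r(r+1)f_s(r)U(r)-\int_r^1(2x+1)Uf_s\,dx .
\end{equation}
The density $f$ is log-concave, so $\int T^2f_s\,dx=\int x^2f\,dx<\infty$. Thus $T$ is monotone and integrable on $(-1,1)$, which implies $(r+1)U(r)\to0$ as $r\downarrow-1$. We let $r\downarrow-1$ in (\ref{parts}) and use (\ref{chord}), (\ref{affine}) and (\ref{hfacts}). This gives
\begin{equation}\label{linear}
\int_{-1}^1(2x+1)Uf_s\,dx\ge-\sigma_s^2\Big(\frac{\beta_s}b-1\Big).
\end{equation}

\step3 Since $T=x+U$ pushes $f_s$ forward to $f$,
$$
\int(x^2+x)f\,dx=\int_{-1}^1(T^2+T)f_s\,dx=\sigma_s^2+\int_{-1}^1(2x+1)Uf_s\,dx+\int_{-1}^1U^2f_s\,dx .
$$
By (\ref{linear}), the left side of (\ref{key}) is at least $2\sigma_s^2+\int U^2f_s\,dx$. This proves (\ref{key}) and shows that equality requires $U=0$, that is, $f=f_s$. Conversely, $f=f_s$ gives equality.\eop

\section{Some remarks}

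\subsection{Optimality of the biorthogonal code}

Suppose that one of $2d$ equally likely signals $\alpha u_1,\dots,\alpha u_{2d}$, with $u_i\in S^{d-1}$ and $\alpha>0$, is observed in standard Gaussian noise in $\R^d$. Maximum likelihood decoding succeeds with probability
$$
\frac1{2d}\int_{\R^d}\max_i\frac{e^{-\|x-\alpha u_i\|^2/2}}{(2\pi)^{d/2}}\,dx=\frac{e^{-\alpha^2/2}}{2d}\,E\Big[\exp\Big(\alpha\max_i\langle u_i,G\rangle\Big)\Big].
$$
The first inequality in (\ref{sharp}) is trivially true for $t\le0$, so it is a stochastic domination. Hence, for every $\alpha>0$, the success probability is maximized exactly when the $u_i$ are $\pm w_1,\dots,\pm w_d$ for an orthonormal basis. This removes the symmetry assumption from the equal energy case of \cite[Theorem 3.2]{BKT} with $2d$ signals. It is the counterpart for $2d$ signals of the weak simplex theorem of \cite{M1}.

\subsection{Other values of $n$ and $d$}

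By (\ref{Theta}), $\Theta(0+)$ is finite. Letting $t\downarrow0$ in (\ref{general}), we see that every polytope with at most $n$ facets that contains $B^d$ has volume at least $2^de^{(2d-n)\Theta(0+)}$. We do not claim that this bound, or (\ref{general}), is sharp when $n\ne2d$. In particular, we have not determined the maximum of ${\cal M}$ on ${\cal G}_{n,d}$ for $d+1<n<2d$ or for $n>2d$. Our argument is sharp for the cube because its marginals in the directions of the facet normals are exactly the extremal densities of Theorem \ref{oned}. It also relies on log-concavity, and so it does not give the analogue for $2d$ caps of the spherical theorem in \cite{JLTW}.

\section{Appendix}

We verify the properties of $\lambda,\delta,\Psi$ and $\nu$ used in Sections 2 and 3.

\begin{lem}\label{app}
(i) The function $\delta$ is an increasing diffeomorphism from $\R$ onto $(0,\infty)$, and (\ref{Psi}) holds.

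(ii) For $y\ge2$ we have $\nu(y)\asymp y\varphi(y)$ and $1-\nu(y)\ge c$. For all $y>0$ we have $\nu(y)\le C(1+y^2)\Psi(y)$.
\end{lem}

\pf (i) Direct calculation gives
$$
\delta(\tau)=E[\tau-Z_1\mid Z_1\le\tau]>0,\qquad \lambda'=-\lambda\delta,\qquad
\delta'=1-\lambda\delta={\rm Var}(Z_1\mid Z_1\le\tau)>0 .
$$
In particular $0<\lambda\delta<1$. As $\tau\to-\infty$, the expansion of Mills' ratio reads $\lambda(\tau)=|\tau|+|\tau|^{-1}+O(|\tau|^{-3})$, so $\delta\to0$ and $\lambda\delta\to1$. As $\tau\to\infty$, we have $\delta\to\infty$. This proves the assertion on $\delta$ and shows that $0<\nu<1$ and $\nu(0+)=1$.

Differentiating (\ref{defPsi}), we get $\Psi'(\delta)\delta'=-\lambda(1+\lambda')=-\lambda\delta'$. Hence $\Psi'(\delta)=-\lambda$, which means $y\Psi'(y)=-\nu(y)$. A second differentiation gives $\Psi''(\delta)=-\lambda'/\delta'=\lambda\delta/(1-\lambda\delta)$. Since $\Psi$ tends to $0$ at infinity,
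\begin{equation}\label{Psiint}
\Psi(y)=\int_y^\infty\frac{\nu(z)}z\,dz .
\end{equation}
Thus $\Psi$ is positive and decreasing, and $\Psi(0+)=\infty$.

(ii) Let $y=\delta(\tau)\ge2$. Since $\delta(0)<2$, we have $\tau>0$, and so $\varphi(\tau)\le\lambda(\tau)\le2\varphi(\tau)$. Also $0\le y^2-\tau^2\le2\lambda(\tau)y\le2$, and so $\varphi(\tau)\asymp\varphi(y)$. Therefore $\nu(y)\asymp y\varphi(y)$. The function $\nu$ is continuous, is less than $1$ and tends to $0$ at infinity, so $\sup_{y\ge2}\nu(y)<1$. By (\ref{Psiint}), $\Psi(y)\asymp1-\Phi(y)\asymp\varphi(y)/y$ for $y\ge2$, which gives the last assertion in this range. For $0<y\le2$ it follows from $\nu(y)<1\le\Psi(y)/\Psi(2)$.\eop

\end{document}
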